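\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\BP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\e}{\varepsilon}
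\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Id}{Id}

\title[A divisibility theorem for secant defective manifolds]{A divisibility theorem for secant defective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\BP^N$ be a nonsingular nondegenerate variety of dimension $n$ whose secant variety has dimension $2n+1-\delta<N$, with $\delta\geq 1$. We prove that the dimension of the Gauss image of the secant variety is divisible by $2^{[(\delta+1)/2]}$. This extends Russo's divisibility theorem from manifolds with quadratic entry loci to manifolds with arbitrary entry loci. The proof uses the involution that exchanges the two ends of a secant line. It also gives a divisibility theorem for the ranks of matrices of linear forms along $X$, which is optimal for every $\delta$.
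\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Recall that the {\em secant defect} of a nonsingular nondegenerate variety $X\subset\BP^N$ of dimension $n$ is
$$\delta=2n+1-\dim\Sec(X).$$
It is the dimension of the {\em entry locus} of a general point $z\in\Sec(X)$, the locus traced on $X$ by the secant lines through $z$. Lazarsfeld and Van de Ven asked (Section 1f of \cite{LV}) whether $\delta$ can be arbitrarily large when $\Sec(X)\neq\BP^N$. All known examples have $\delta\leq 8$. Zak proved that $\delta\leq n/2$, with equality only for the four Severi varieties, which have $\delta=1,2,4,8$ (\cite{Zak}). Nash observed in \cite{N2} that known results give $\delta\leq (n-1)/2$ for $n\geq17$.

Much more is known for LQEL-manifolds, those for which the components of a general entry locus are quadrics. Russo proved (Theorem 2.8 of \cite{R}) that for these
\begin{equation}\label{e.Russo}
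2^{[\frac{\delta-1}{2}]}\ \mbox{ divides }\ n-\delta .
\end{equation}
This explains the numbers $1,2,4,8$. It is also a key step in the classification of special quadratic birational transformations by Russo (\cite{R}) and by Fu and Hwang (\cite{FH}). Nash gave two further proofs, one from the $K$-theory of quadrics (\cite{N1}) and one, under a hypothesis on the tangential projection, from Landsberg's Clifford modules (\cite{L}, \cite{N2}). All three proofs depend on quadrics lying on $X$. Without them \eqref{e.Russo} is false: a general quadric section of the Cayley plane has $n=15$ and $\delta=6$.

In this paper we show that divisibility holds with no assumption on the entry loci, once $n-\delta$ is replaced by the right invariant. Let $z$ be a general point of the line joining two general points $x,y\in X$. The {\em contact locus} is the set of points of $X$ whose projective tangent space is contained in that of $\Sec(X)$ at $z$ (see \cite{CC}). We write $\gamma$ for its dimension at $y$. Our main result is the following.

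\begin{theorem}\label{t.main}
Let $X\subset\BP^N$ be a nonsingular nondegenerate variety of dimension $n$ with $\delta\geq1$ and $\Sec(X)\neq\BP^N$. Then $\delta\leq\gamma<n$, the Gauss image of $\Sec(X)$ has dimension $2(n-\gamma)$, and
$$2^{[\frac{\delta-1}{2}]}\ \mbox{ divides }\ n-\gamma .$$
\end{theorem}

\begin{corollary}\label{c.main}
In Theorem \ref{t.main}, we have $n\geq\delta+2^{[\frac{\delta-1}{2}]}$. Moreover, $\delta\leq 8$ unless the dimension of the Gauss image of $\Sec(X)$ is a multiple of $32$.
\end{corollary}

The inequality is an equality for the Veronese surface and for the Cayley plane. We do not prove that $\delta$ is bounded, so the question of \cite{LV} is not settled here.

The same method gives the following result, in which $\Sec(X)=\BP^N$ is allowed.

\begin{theorem}\label{t.matrix}
Let $X\subsetneq\BP^N$ be a nonsingular nondegenerate variety with $\delta\geq1$. Suppose that a matrix of linear forms has rank $r$ at a general point of $X$ and rank $2r$ at a general point of $\Sec(X)$. Then $2^{[\frac{\delta-1}{2}]}$ divides $r$.
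\end{theorem}

In Section \ref{s.statement} we state a more general result, which contains both Theorem \ref{t.main} and \eqref{e.Russo}. Its proof, in Section \ref{s.proof}, has two ingredients. The first, in Section \ref{s.root}, is a local computation along the fixed divisor of the involution exchanging the ends of a secant line. It produces a vector bundle $\sK$ with an exact sequence
$$0\to\sK\to\sO_F^{\oplus 2m}\to\sK(1)\to0$$
on the locus $F\subset X$ of points whose tangent spaces pass through a general point of $\Sec(X)$. The second, in Section \ref{s.BL}, is an integrality argument. For LQEL-manifolds the components of $F$ are quadrics, and \cite{N1} exploits a relation of this shape in their $K$-theory. Chern class computations go back further, to the work \cite{FR} on Severi varieties. In general we know nothing about the topology of $F$. We therefore let $F$ move, and apply the Barth--Larsen theorem to the total space of the family.

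\bigskip
We work over the complex numbers. Varieties are irreducible, and a nonsingular variety is called a manifold. Projective spaces and bundles parametrize one-dimensional subspaces.

\section{Statement of the general divisibility theorem}\label{s.statement}

From now on, $X\subsetneq\BP V$ is a nondegenerate projective manifold of dimension $n$ with $\delta\geq1$. We write $\widehat X\subset V$ for its affine cone and $\hT_xX\subset V$ for the affine tangent space at $x\in X$. These spaces form a vector bundle $\hT X$ of rank $n+1$.

\begin{notation}\label{n.S}
The map sending two distinct points of $X$ to their span extends to a morphism to $\Gr(2,V)$ from the blow-up of $X\times X$ along the diagonal. Let $\sP$ be the pull-back of the tautological bundle and put $S=\BP\sP$. This is a projective manifold of dimension $2n+1$, with morphisms
$$x,y:S\to X,\qquad s:S\to\Sec(X).$$
Exchanging the two factors of $X\times X$ gives an involution $\iota$ of $S$ with $s\circ\iota=s$. Its fixed locus is the nonsingular divisor $D\subset S$ lying over the exceptional divisor. As a scheme, $D$ is the locus where $x=y$. Let
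$$S\stackrel{\sigma}{\longrightarrow}Z\longrightarrow\Sec(X)$$
be the Stein factorization of $s$. For a general point $z\in Z$, we write $\hT_z\subset V$ for the affine tangent space of $\Sec(X)$ at the image of $z$. It has dimension $2n+2-\delta$. A general point of $S$ is written as $(x,y,z)$ with $z\in Z$. By Terracini's lemma, the addition map
\begin{equation}\label{e.add}
\hT_xX\oplus\hT_yX\longrightarrow\hT_z
\end{equation}
is surjective at such a point.
\end{notation}

\begin{definition}\label{d.split}
Let $\Lambda$ be a family of subspaces $\Lambda_z\subset\hT_z$ forming an algebraic vector bundle on a nonempty open subset of $Z$. We call $\Lambda$ a {\em split distribution} if, for a general $(x,y,z)\in S$, the inverse image of $\Lambda_z$ under \eqref{e.add} has the form $R_x\oplus R_y$ for some subspaces $R_x\subset\hT_xX$ and $R_y\subset\hT_yX$. Its {\em corank} is $\dim\hT_z/\Lambda_z$.
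\end{definition}

\begin{theorem}\label{t.split}
The corank of a split distribution is divisible by $2^{[\frac{\delta+1}{2}]}$.
\end{theorem}

\begin{example}\label{e.LQEL}
Let $X$ be an LQEL-manifold. Then $x$ and $y$ map a general fiber $\sigma^{-1}(z)$ onto a nonsingular quadric $Q\subset X$ of dimension $\delta$ (\cite{R}). Let $\Lambda_z$ be its linear span in $V$, which has dimension $\delta+2$. The kernel of \eqref{e.add} has dimension $\delta$, so the inverse image of $\Lambda_z$ has dimension $2\delta+2$. It contains $\hT_xQ\oplus\hT_yQ$, hence equals it. Thus $\Lambda$ is split of corank $2(n-\delta)$, and Theorem \ref{t.split} gives \eqref{e.Russo}.
\end{example}

The next proposition supplies split distributions on every manifold with $\Sec(X)\neq\BP V$. A linear form $h\in V^*$ vanishing on $\hT_xX$ restricts to a function on $\widehat X$ which is critical at the nonzero points over $x$. Its Hessian is a quadratic form ${\rm II}_x(h)$ on $\hT_xX$, well defined up to a nonzero scalar. In the same way, a linear form $h\in\hT_z^{\perp}$ defines a quadratic form ${\rm II}_z(h)$ on $\hT_z$.

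\begin{proposition}\label{p.Gauss}
Let $\sH_z\subset\hT_z^{\perp}$ be subspaces forming an algebraic vector bundle on a nonempty open subset of $Z$. Then the subspaces
$$\Lambda_z=\bigcap_{h\in\sH_z}\Ker{\rm II}_z(h)$$
form a split distribution, with $R_x=\bigcap_{h\in\sH_z}\Ker{\rm II}_x(h)$ and likewise for $R_y$.
\end{proposition}

\begin{proof}
At a general point, addition is a submersion from $\widehat X\times\widehat X$ to the cone over $\Sec(X)$, with differential \eqref{e.add}. The pull-back of $h$ is the function $(a,b)\mapsto h(a)+h(b)$. Hence the pull-back of ${\rm II}_z(h)$ under \eqref{e.add} is the orthogonal sum of ${\rm II}_x(h)$ and ${\rm II}_y(h)$. As \eqref{e.add} is surjective, the inverse image of $\Ker{\rm II}_z(h)$ is $\Ker{\rm II}_x(h)\oplus\Ker{\rm II}_y(h)$. Now intersect over $h\in\sH_z$.
\end{proof}

\begin{example}\label{e.table}
The table lists some manifolds with $\Sec(X)\neq\BP V$. In the last column, $X_k$ is the intersection of the Cayley plane $\mathbb{OP}^2\subset\BP^{26}$ with $k\leq3$ general hypersurfaces of degree at least $2$.

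\medskip
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|}
\hline $X$ & $v_2(\BP^2)$ & $\BP^2\times\BP^2$ & $\Gr(2,l)$, $l\geq 6$ & $\mathbb{OP}^2$ & $X_k$\\
\hline $n$ & $2$ & $4$ & $2l-4$ & $16$ & $16-k$\\
\hline $\delta$ & $1$ & $2$ & $4$ & $8$ & $8-2k$\\
\hline $\gamma$ & $1$ & $2$ & $4$ & $8$ & $8-k$\\
\hline $n-\gamma$ & $1$ & $2$ & $2l-8$ & $8$ & $8$\\
\hline
\end{tabular}
\end{center}
\medskip

To check the last column, note that the secant lines of $\mathbb{OP}^2$ through a general point of its secant variety form a complete family of dimension $8$. Requiring both ends to lie on $X_k$ imposes $2k$ ample conditions. So $\Sec(X_k)=\Sec(\mathbb{OP}^2)$, which determines $\delta$ and, by Theorem \ref{t.main}, also $\gamma$. The manifolds $X_1$ and $X_2$ show that $n-\delta$ can differ from $n-\gamma$, and $X_1$ violates \eqref{e.Russo}.
\end{example}

\begin{example}\label{e.quadric}
The nonsingular quadric $\Q^{\delta}\subset\BP^{\delta+1}$ has secant defect $\delta$. Clifford multiplication on spinors, or between the two half-spin modules when $\delta$ is even, is a square matrix of linear forms of size $2^{[(\delta+1)/2]}$. It is invertible off the quadric and has rank $2^{[(\delta-1)/2]}$ on it (see \cite{BEH}). So the exponent in Theorem \ref{t.matrix} is optimal for every $\delta$.
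\end{example}

\section{Invariant square roots}\label{s.root}

\begin{lemma}\label{l.dominant}
The morphism $\sigma|_D:D\to Z$ is surjective, and $\sigma\circ\iota=\sigma$.
\end{lemma}

\begin{proof}
Let $v\in V$ represent a general point of $\Sec(X)$. Since $v\notin\widehat X$, the set $s^{-1}([v])\setminus D$ is isomorphic to the closed subset $\{a\in\widehat X\mid v-a\in\widehat X\}$ of $V$, so it is affine. Every component of $s^{-1}([v])$ is projective of dimension $\delta\geq1$ and therefore meets $D$. This proves the first claim. The involution $\iota$ commutes with $s$, so it acts on $Z$. It fixes $D$ pointwise, so this action is trivial.
\end{proof}

\begin{notation}\label{n.open}
Let $Z^o\subset Z$ be a nonempty open subset such that
\begin{itemize}
\item[(1)] $Z^o$ is \'etale over the nonsingular locus of $\Sec(X)\setminus X$; and
\item[(2)] $S^o=\sigma^{-1}(Z^o)$ and $D^o=D\cap S^o$ are smooth over $Z^o$.
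\end{itemize}
Such a subset exists by generic smoothness, and we shrink it whenever convenient. A fiber $F$ of $D^o\to Z^o$ is projective and nonsingular, of pure dimension $\delta-1$.

A point of $D$ consists of a point $x\in X$, a tangent line at $x$, and a point on that line. If the last point differs from $x$, it determines the line. Hence $D^o$ is an open subset of the projective bundle $\BP(\hT X)$ over $X$, and $x$ embeds $F$ in $X$.
\end{notation}

On $S^o$, the line bundle $\sZ=s^*\sO(-1)$ is a subbundle of $\sP$. Since $s(S^o)\cap X=\emptyset$, the subbundles $x^*\sO(-1)$ and $y^*\sO(-1)$ are both complements of $\sZ$ in $\sP$. The complements of $\sZ$ form an affine bundle under $\Hom(\sP/\sZ,\sZ)$, so these two have a midpoint $\sW\subset\sP$. We have $\sW=w^*\sO(-1)$ for a morphism $w:S^o\to\BP V$ with $w\circ\iota=w$. Geometrically, $w$ is the harmonic conjugate of $s$ with respect to $x$ and $y$. Put
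$$\sL=\Hom(\sW,\sZ).$$
Then $x^*\sO(-1)$ and $y^*\sO(-1)$ are the graphs of $\e$ and $-\e$, for a section $\e\in H^0(S^o,\sL)$. Since $w$ and $s$ are invariant, $\iota$ acts on the sections of $\sL$.

\begin{lemma}\label{l.epsilon}
We have $\iota^*\e=-\e$, the zero scheme of $\e$ is $D^o$, and $\sL|_F\cong\sO_X(1)|_F$.
\end{lemma}

\begin{proof}
The involution exchanges the two graphs. The zero scheme of $\e$ is the scheme where $x=y$, which is $D^o$. On $F$ we have $w=x$, and $\sZ$ is trivial.
\end{proof}

\begin{definition}\label{d.root}
Let $\sT$ be an algebraic vector bundle on $Z^o$. An {\em invariant square root} on $\sT$ is a section $J\in H^0(S^o,\End(\sigma^*\sT)\otimes\sL)$ such that
$$\iota^*J=J\qquad\mbox{and}\qquad J^2=\e^2\Id .$$
\end{definition}

The obvious square root $\e\Id$ is not invariant. Invariance forces $J$ to have constant rank along $D^o$.

\begin{proposition}\label{p.exact}
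Let $J$ be an invariant square root on $\sT$. Then $\sT$ has even rank $2m$, the kernel $\sK$ of $J|_{D^o}$ is a vector bundle of rank $m$ on $D^o$, and $J$ gives an exact sequence
$$0\to\sK\to\sigma^*\sT|_{D^o}\to\sK\otimes\sL\to0 .$$
In particular, on a fiber $F$ of $D^o\to Z^o$ we have an exact sequence
\begin{equation}\label{e.seq}
0\to\sK|_F\to\sO_F^{\oplus2m}\to\sK|_F(1)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Near any point of $D^o$, choose frames of $\sigma^*\sT$, $\sW$ and $\sZ$ that are pulled back by $\sigma$, $w$ and $s$ respectively. These frames are $\iota$-invariant. So $J$ becomes a matrix of invariant functions, and $\e$ becomes an anti-invariant local equation of $D$. As $S$ and $D$ are nonsingular, there are local analytic coordinates $(\e,u_1,\ldots,u_{2n})$ on $S$. Replacing $u_i$ by $\frac12(u_i+\iota^*u_i)$, we may assume that the $u_i$ are invariant. Then $J$ is even in $\e$:
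$$J=J_0(u)+\e^2J_1(u)+O(\e^4).$$
Comparing coefficients in $J^2=\e^2\Id$ gives
$$J_0^2=0,\qquad J_0J_1+J_1J_0=\Id .$$
The first equation says $\im J_0\subset\Ker J_0$. By the second, every $a\in\Ker J_0$ satisfies $a=J_0J_1a$. So $\Ker J_0=\im J_0$ at every point of $D^o$, which proves the first assertions. The sequence \eqref{e.seq} follows from Lemma \ref{l.epsilon}.
\end{proof}

\begin{remark}
On the nonsingular quotient $S^o/\iota$, the operator $J$ is a matrix factorization of the equation of the branch divisor. The computation above is the familiar fact that a matrix factorization has locally free cokernel on the nonsingular locus of its hypersurface (\cite{E}). Proposition \ref{p.exact} thus provides a substitute for the spinor bundles of a quadric on an arbitrary entry locus.
\end{remark}

\section{An integrality result}\label{s.BL}

We use the following form of the Barth--Larsen theorem.

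\begin{theorem}[\cite{La}; see also Section 3.2 of \cite{Laz}]\label{t.BL}
Let $Y\subset\BP^M$ be a projective manifold of dimension $n$. Then $\pi_i(\BP^M,Y)=0$ for $i\leq2n-M+1$, and $H^i(\BP^M,\Z)\to H^i(Y,\Z)$ is an isomorphism for $i\leq 2n-M$.
\end{theorem}

\begin{proposition}\label{p.integral}
If a vector bundle on $Z^o$ carries an invariant square root, then its rank is divisible by $2^{[\frac{\delta+1}{2}]}$.
\end{proposition}

\begin{proof}
Let $m$ and $\sK$ be as in Proposition \ref{p.exact}, and put $j=[\frac{\delta-1}{2}]$. We must show that $2^j$ divides $m$, and we may assume $j\geq1$.

A general linear projection embeds $X$ in $\BP^M$, where $M=\dim\Sec(X)=2n+1-\delta$. Here $2n-M=\delta-1\geq2j$. Let $H$ be the hyperplane class of $X$, and $t$ that of $\BP^j$. Theorem \ref{t.BL} gives two facts.
\begin{itemize}
\item[(a)] $H^{2i}(X,\Q)=\Q H^i$ for $i\leq j$.
\item[(b)] A linear embedding $\BP^j\to\BP^M$ is homotopic to a map into $X$. Hence there is a continuous map $f:\BP^j\to X$ with $f^*H=t$.
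\end{itemize}

Put $P=\BP(\hT X)\subset X\times\BP V$, and let $\ell\in H^2(P,\Z)$ be the pull-back of the hyperplane class of $\BP V$. Extend $\sK$ from the open subset $D^o\subset P$ to a coherent sheaf on $P$. As $P$ is a projective manifold, this sheaf has a finite locally free resolution, and so defines a class $\kappa$ in the topological $K$-group of $P$. By (a) and the projective bundle formula, there are rational numbers $a_0,\ldots,a_j$ such that
\begin{equation}\label{e.ch}
\ch_i(\kappa)\in a_iH^i+\ell\cdot H^{2i-2}(P,\Q)\qquad\mbox{for } i\leq j.
\end{equation}

We compute the $a_i$ by restricting to a fiber $F\subset D^o$. There $\ell$ vanishes and $\kappa$ is the class of $\sK|_F$. So \eqref{e.seq} gives
$$(1+e^H)\ch(\kappa)|_F=2m .$$
Since $H$ is ample on $F$ and $\dim F=\delta-1\geq j$, the classes $H^i|_F$ are nonzero for $i\leq j$. Therefore
\begin{equation}\label{e.series}
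\sum_{i=0}^ja_it^i=\frac{2m}{1+e^t}\qquad\mbox{in } \Q[t]/(t^{j+1}).
\end{equation}

The complex vector bundle $f^*\hT X$ on $\BP^j$ has rank $n+1>j$, so it has a nowhere vanishing continuous section. This section lifts $f$ to a continuous map $g:\BP^j\to P$, and trivializes the pull-back of the tautological line bundle. Thus $g^*H=t$ and $g^*\ell=0$. By \eqref{e.ch} and \eqref{e.series}, with $\eta=e^t-1$,
$$\ch(g^*\kappa)=\frac{2m}{2+\eta}=\sum_{i=0}^j(-1)^i\frac{m}{2^i}\,\eta^i .$$
The Chern character maps the $K$-group of $\BP^j$ onto the lattice with basis $1,\eta,\ldots,\eta^j$. Hence $m/2^j$ is an integer.
\end{proof}

\section{Proof of the theorems}\label{s.proof}

By Proposition \ref{p.integral}, it remains to construct invariant square roots.

\subsection{Proof of Theorem \ref{t.split}}
Shrink $Z^o$ so that $\Lambda$ is defined on it, and let $\sT$ be the vector bundle with fibers $\hT_z/\Lambda_z$. At a general point $(x,y,z)$ of $S^o$, we have
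$$\sT_z=(\hT_xX/R_x)\oplus(\hT_yX/R_y).$$
Let $J$ act as $\e$ on the first summand and as $-\e$ on the second. Then $J^2=\e^2\Id$. The involution exchanges the summands and changes the sign of $\e$, so $\iota^*J=J$. We have to show that $J$ is regular on all of $S^o$.

This is a local question. Trivialize $\sL$, so that $\e$ is a function. The bundles $x^*\hT X$ and $y^*\hT X$ agree on $D$. Consider the locally free sheaf
$$\sJ=\{(a,b)\in x^*\hT X\oplus y^*\hT X\ \mid\ a|_D=b|_D\}.$$
For a section $(a,b)$ of $\sJ$, the $V$-valued function $a-b$ is divisible by $\e$. We can therefore define
$$\mu(a,b)=\frac{a-b}{\e},\qquad \theta(a,b)=(\e a,-\e b).$$
The map $\theta$ is an endomorphism of $\sJ$. The map $\mu$ takes values in $\hT_z$ at a general point, hence at every point.

We claim that $\mu$ maps the fiber of $\sJ$ onto $\hT_z$ at every point $p\in S^o$ over $z\in Z^o$. If $p\notin D$, the image is $\hT_xX+\hT_yX$. This equals $\hT_z$ because $\sigma$ is smooth at $p$.

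Suppose that $p\in D^o$. Choose local analytic coordinates $u=(u_1,\ldots,u_n)$ on $X$ centered at $x(p)$, and a local lift $\varphi(u)\in V$ of the embedding. The sections $\varphi,\partial_1\varphi,\ldots,\partial_n\varphi$ form a frame of $\hT X$. The components of $u(x)-u(y)$ generate the ideal of $D$. So $(u(x)-u(y))/\e$ is regular, and its value at $p$ is a nonzero vector $v\in\C^n$ giving the direction of the tangent line. Since $s(p)\neq x(p)$, the point $s(p)$ is represented by $\partial_v\varphi(0)+\lambda\varphi(0)$ for some $\lambda\in\C$. The morphism $D^o\to Z^o$ is smooth at $p$. Differentiating $\partial_v\varphi(u)+\lambda\varphi(u)$ with respect to $\lambda$, $v$ and $u$, we see that $\hT_z$ is spanned by
\begin{equation}\label{e.span}
\varphi(0),\qquad\partial_i\varphi(0),\qquad\partial_v\partial_i\varphi(0)\qquad(1\leq i\leq n).
\end{equation}
For a local section $a$ of $\hT X$, the pair $\tilde a=(x^*a,y^*a)$ is a section of $\sJ$, and
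$$\mu(\theta\tilde a)(p)=2a(0),\qquad\mu(\tilde a)(p)=\partial_va(0).$$
Taking $a=\varphi$ and $a=\partial_i\varphi$, we obtain all the vectors in \eqref{e.span}. This proves the claim.

Hence the induced map $\bar\mu:\sJ\to\sigma^*\sT$ is surjective. At a general point its kernel is $R_x\oplus R_y$, which is preserved by $\theta$. Since $\sigma^*\sT$ is torsion-free, $\theta$ preserves the sheaf $\Ker\bar\mu$. So $\theta$ induces a regular endomorphism of $\sigma^*\sT$. At a general point this endomorphism is $J$. Thus $J$ is an invariant square root on $\sT$, and Proposition \ref{p.integral} applies. \qed

\subsection{Proof of Theorem \ref{t.main} and Corollary \ref{c.main}}
Apply Proposition \ref{p.Gauss} with $\sH_z=\hT_z^{\perp}$. Then $\Lambda_z$ is the kernel of the differential of the Gauss map of the cone over $\Sec(X)$. So the corank of $\Lambda$ is the dimension of the Gauss image. This dimension is positive, because $\Sec(X)$ is a nondegenerate proper subvariety of $\BP V$ and hence is not linear.

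Fix a general point $x\in X$, and consider the rational map $y'\mapsto\hT_xX+\hT_{y'}X$ from $X$ to a Grassmannian. Near a general point $y$, its fiber through $y$ is the set of $y'$ with $\hT_{y'}X\subset\hT_xX+\hT_yX$. This is the contact locus. The kernel of the differential at $y$ consists of the directions lying in $\Ker{\rm II}_y(h)$ for all $h\in\hT_z^\perp$. By generic smoothness, $\dim R_y=\gamma+1$. By symmetry, $\dim R_x=\gamma+1$ as well. So the corank of $\Lambda$ is $2(n-\gamma)$. It follows that $\gamma<n$, and Theorem \ref{t.split} gives the divisibility.

The space $R_x\oplus R_y$ contains the kernel of \eqref{e.add}, so $R_y$ contains the $\delta$-dimensional space $\hT_xX\cap\hT_yX$. It also contains the line over $y$, which does not lie in $\hT_xX$. Hence $\gamma\geq\delta$. This proves Theorem \ref{t.main}.

For the corollary, we have $n-\delta\geq n-\gamma\geq 2^{[(\delta-1)/2]}$. If $\delta\geq9$, then $2(n-\gamma)$ is divisible by $32$. \qed

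\subsection{Proof of Theorem \ref{t.matrix}}
Write the matrix as a linear map $A:V\to\Hom(E,E')$. Shrink $Z^o$ so that $A$ has rank $2r$ at the image of every $z\in Z^o$. Let $\sT$ and $\sT'$ be the vector bundles on $Z^o$ with fibers $E/\Ker A(z)$ and $\im A(z)$. Then $A$ gives an isomorphism $\sZ\otimes\sigma^*\sT\to\sigma^*\sT'$.

At a general point of $S^o$, the matrices $A(x)$ and $A(y)$ have rank $r$, and their linear combination $A(z)$ has rank $2r$. Hence
$$\Ker A(z)=\Ker A(x)\cap\Ker A(y),\qquad\im A(z)=\im A(x)\oplus\im A(y).$$
So $A(w)$ annihilates $\Ker A(z)$ and has image in $\im A(z)$. By continuity, this holds on all of $S^o$. Thus
$$J=A(z)^{-1}A(w):\ \sW\otimes\sigma^*\sT\longrightarrow\sZ\otimes\sigma^*\sT$$
is regular on $S^o$. It is invariant because $w$ and $\sigma$ are.

In local frames $\hat w$ of $\sW$ and $\hat z$ of $\sZ$, the points $x$ and $y$ are represented by $\hat w\pm\e\hat z$. So $J+\e\Id$ and $J-\e\Id$ have rank at most $r$ on a space of dimension $2r$. Off $D$, their kernels are therefore complementary, and $J^2=\e^2\Id$. Thus $J$ is an invariant square root, and Proposition \ref{p.integral} shows that $2^{[(\delta+1)/2]}$ divides $2r$. \qed

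\begin{remark}
Theorem \ref{t.main} gives the possible dimensions of Severi varieties without first showing that their entry loci are quadrics. Indeed, $n-\gamma\geq\delta$ holds whenever $\delta\geq 1$ and $\Sec(X)\neq\BP V$ (Corollary 7.3 of \cite{L}; see also Section 3 of \cite{N2}). If $n=2\delta$, this forces $n-\gamma=\delta$. So $2^{[(\delta-1)/2]}$ divides $\delta$, which means that $\delta=1,2,4$ or $8$.
\end{remark}

\end{document}
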